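\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\HH}{\mathbb H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\textbf{Near-Ramanujan double covers of hyperbolic surfaces, uniformly in the genus}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Marcus, Spielman and Srivastava proved that every finite graph has a double cover whose new eigenvalues do not exceed the spectral radius of the universal cover. We prove an asymptotically sharp analogue for closed hyperbolic surfaces. If the systole exceeds a constant depending only on $\varepsilon$, then some double cover has no new Laplace eigenvalue below $\frac14-\varepsilon$. Nothing is assumed about the genus or the spectral gap of the surface. We deduce that every closed hyperbolic surface carries a flat orthogonal bundle, of rank bounded in terms of $\varepsilon$ alone, whose spectrum lies above $\frac14-\varepsilon$.
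\end{abstract}

\section{Introduction}

A double cover of a graph is described by signs on the edges, and its new eigenvalues are those of the signed adjacency matrix. Bilu and Linial \cite{BL} asked how small these can be made. Marcus, Spielman and Srivastava \cite{MSS} showed that the largest one can always be kept at or below the spectral radius of the universal covering tree; see \cite{HPS} for covers of higher degree. The two-sided form of this statement is false \cite{X}. For a Laplacian only one side matters.

For hyperbolic surfaces the corresponding threshold is $\frac14$, the bottom of the spectrum of the hyperbolic plane $\HH$. Hide and Magee \cite{HM} proved that random covers of a cusped surface have no new eigenvalues below $\frac14-\varepsilon$. For closed surfaces the bound $\frac3{16}-\varepsilon$ was obtained in \cite{MNP}. Covers reaching $\frac14-\varepsilon$ were constructed in \cite{LM}, and they were shown to be typical in \cite{MPH}, with a polynomial rate in \cite{HMT}. The survey \cite{MN} describes these developments. In all of them the base surface is fixed and the degree tends to infinity, so the degree needed for a given $\varepsilon$ depends on the surface.

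The purpose of this paper is to treat the opposite regime, in which the degree is two and the surface varies. The question is whether one can choose fluxes $0$ or $\frac12$ through the handles of a surface so that
\begin{equation}\label{goal}
\int|\nabla u|^2\ \ge\ \Big(\frac14-\varepsilon\Big)\int|u|^2
\end{equation}
for all sections $u$ of the resulting flat line bundle. Short geodesics can make this impossible, see Section 2. We prove that they are the only obstruction. Double covers of surfaces are also the subject of a recent preprint of Hatcher and Petri \cite{HP}. Its full text was not available for a detailed comparison, and nothing from it is used here.

There are two difficulties. First, the estimate must not depend on the size of the surface. For random signings of graphs on $n$ vertices, the near-optimal bound of \cite{MOP} requires a local tree-like structure at a scale which grows with $n$. The interlacing method of \cite{MSS} has no such restriction, but it uses that each sign is a perturbation of rank one. Second, signs on a surface have to satisfy a flatness condition at every point, so they cannot be chosen independently.

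The text is organized as follows. Section 2 states the results. In Section 3 we prove a matrix discrepancy bound which does not depend on the dimension. In Section 4 we apply it to operators of finite range on graphs of large girth. In Section 5 we construct a connected subset of the surface which comes close to every point but carries almost none of the mass of a low eigenfunction. In Section 6 we restore flatness along this set and prove (\ref{goal}). Surfaces with short geodesics are treated in Section 7.

\section{The main results}

Surfaces are closed, connected and orientable, and have curvature $-1$. The systole $\sys X$ is the length of a shortest closed geodesic. For an orthogonal representation $\pi$ of the fundamental group, let $\lambda(X,\pi)$ be the lowest eigenvalue of the Laplacian on the associated flat bundle. Connected double covers correspond to non-trivial characters $\chi$ with values $\pm1$, and the lowest new eigenvalue of the cover is $\lambda(X,\chi)$.

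\medskip
\noindent{\bf Theorem 6.1.} {\em There are absolute constants $C$ and $\sigma_0$ such that every surface $X$ with $\sigma=\sys X\ge\sigma_0$ has a connected double cover with}
\[
\lambda(X,\chi)\ \ge\ \frac14-C\Big(\frac{\log\log\sigma}{\log\sigma}\Big)^2 .
\]

The number $\frac14$ is optimal, see Corollary \ref{cor}. Some hypothesis on short geodesics is needed, by the following elementary example, for which no novelty is claimed. Attach three one-holed tori to a pair of pants. The three cuffs are null-homologous, so every character is trivial on the pants. When the cuffs are pinched, a test function supported on the pants shows that $\max_\chi\lambda(X,\chi)\to0$.

The hypothesis can be removed if bundles of bounded rank are allowed.

\medskip
\noindent{\bf Theorem 7.1.} {\em For every $\varepsilon>0$ there is $n(\varepsilon)$ with the following property. Every surface $X$ has a cover $X_1$ of degree at most $n(\varepsilon)$ and an infinite tower $X_1\leftarrow X_2\leftarrow\cdots$ of connected double covers, in which no step creates an eigenvalue below $\frac14-\varepsilon$. In particular, $\lambda(X,\pi)\ge\frac14-\varepsilon$ for some orthogonal representation $\pi$ of dimension at most $n(\varepsilon)$.}

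\medskip
We make no claim about the new eigenvalues of the preliminary cover $X_1\to X$.

Below, $C$ and $c$ denote positive absolute constants, except in Section 4, where they may depend on the maximal degree. We use the Lov\'asz local lemma \cite[Ch.~5]{AS} in the following form. Suppose that finitely many events $A$ are determined by independent variables, and that numbers $x_A\in(0,1)$ satisfy $\mathbb P(A)\le x_A\prod(1-x_B)$, the product being over the other events which share a variable with $A$. Then with positive probability none of the events occurs.

\section{A discrepancy inequality}

Let $\Gamma$ be a finite graph with edge set $E$ and degrees at most $\Delta\ge2$. Distances between edges are measured in the line graph. A {\em signing} is a map $s:E\to\{\pm1\}$.

Fix integers $\ell,r\ge1$. A {\em local family} consists of a number $\delta\in(0,\frac14]$, a set $I\subset E$, and finitely many vectors $c_i=c_i(s)$ in a Euclidean space. Each index $i$ is attached to an edge $e(i)\in I$, with at most $r$ indices per edge. We require that
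\begin{itemize}
\item $\|c_i\|\le1$;
\item $c_i$ depends only on the signs of edges outside $I$ within distance $2\ell$ of $e(i)$;
\item $\ip{c_i}{c_j}=0$ whenever $\dist(e(i),e(j))>2\ell$.
\end{itemize}

\begin{theorem}\label{disc}
Let $N$ local families be given. Put $D=r(2\Delta)^{4\ell+1}$ and $\Lambda=\log(160ND^3)$. There is a signing such that, for each of the families and every vector $x$,
\begin{equation}\label{discineq}
\Big|\sum_i s(e(i))\ip{x}{c_i}^2\Big|\ \le\ 110\,\delta\sum_i\ip{x}{c_i}^2+4r\Lambda\delta^{-3}\|x\|^2 .
\end{equation}
\end{theorem}

Applying the local lemma to events with connected support is an idea from \cite{BL}. The inequality is related to Rudelson's lemma \cite{R}, and the approximation below is a greedy form of Maurey's empirical method.

\begin{proof}
Let $\varphi(t)=t^2\big(1-|\log_2|t||\big)_+$. This function vanishes unless $\frac12\le|t|\le2$, takes values in $[0,2]$, and is $4$-Lipschitz. Moreover
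\begin{equation}\label{dyadic}
\sum_{k\ge0}4^{-k}\varphi(2^kt)=t^2\qquad(|t|\le1).
\end{equation}
Given a family and an integer vector $\nu=(\nu_j)$, put $|\nu|=\sum|\nu_j|$ and
\[
\beta_i=\delta\Big\langle\sum_j\nu_jc_j,\,c_i\Big\rangle,\qquad
n(\nu)=\#\{i:\tfrac12\le|\beta_i|\le2\},\qquad
F(\nu)=\sum_is(e(i))\varphi(\beta_i).
\]
We first find a signing such that, for all families and all $\nu$,
\begin{equation}\label{witness}
|F(\nu)|\le\delta n(\nu)+M|\nu|,\qquad M=2r\Lambda/\delta .
\end{equation}

Call two indices adjacent if their edges are within distance $4\ell$. The quantities $F$, $n$ and $|\nu|$ are additive over the connected components of the support of $\nu$. It is therefore enough to consider connected supports.

Choose the signs independently and uniformly, and condition on those outside $I$. Then the $\beta_i$ are fixed, and $F=\sum_{e\in I}s(e)w_e$ with $0\le w_e\le2r$ and $\sum w_e\le2n(\nu)$. If $n(\nu)=0$, then $F=0$. Otherwise, by Hoeffding's inequality, (\ref{witness}) fails with probability at most
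\[
2\exp\Big(-\frac{(\delta n(\nu)+M|\nu|)^2}{8r\,n(\nu)}\Big)\le2e^{-\Lambda|\nu|}.
\]
If $|\nu|=m$, this event involves only the signs within distance $4\ell$ of the support, so at most $Dm$ signs. At most $(3D)^k$ connected sets of $k$ indices contain a given index. Hence the number of events with $|\nu|=m$ which involve a given sign is at most
\[
ND\sum_k(6D)^k\binom{m-1}{k-1}\le Q^m,\qquad Q=7ND^2 .
\]
Give such an event the weight $(4QD)^{-m}$. The weights of its neighbours sum to at most $Dm\sum_{j\ge1}(4D)^{-j}\le m/3$, so the product in the local lemma is at least $e^{-m}$. Since $2e^{-\Lambda m}\le(4eQD)^{-m}$, any finite set of these events can be avoided. There are only finitely many signings, so one signing avoids them all.

Now let $\|x\|=1$ and $\alpha_i=\ip{x}{c_i}$. Start with $y=0$ and proceed in stages $k=0,1,\dots$. In stage $k$, as long as some $i$ has $|\ip{x-y}{c_i}|>\delta2^{-k}$, add $\pm\delta2^{-k}c_i$ to $y$, with the sign of this inner product. Each step lowers $\|x-y\|^2$ by at least $\delta^24^{-k}$. If stage $k$ has $t_k$ steps, then $\sum t_k4^{-k}\le\delta^{-2}$.

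After stage $k$ we have $y=\delta2^{-k}\sum_j\nu^{(k)}_jc_j$ for an integer vector with $|\nu^{(k)}|\le\sum_{j\le k}2^{k-j}t_j$. Consequently
\begin{equation}\label{budget}
\sum_k4^{-k}|\nu^{(k)}|\le2\delta^{-2}.
\end{equation}
The numbers $\beta_i$ belonging to $\nu^{(k)}$ satisfy $|\beta_i-2^k\alpha_i|\le\delta$. Let $n_k=\#\{i:\frac14\le2^k|\alpha_i|\le4\}$. For all other indices both $\varphi(\beta_i)$ and $\varphi(2^k\alpha_i)$ vanish, and $n(\nu^{(k)})\le n_k$. So (\ref{witness}) gives
\[
\Big|\sum_is(e(i))\varphi(2^k\alpha_i)\Big|\le5\delta n_k+M|\nu^{(k)}| .
\]
Multiply by $4^{-k}$ and sum over $k$. Since $\sum_k4^{-k}n_k\le22\sum\alpha_i^2$, the claim follows from (\ref{dyadic}) and (\ref{budget}).
\end{proof}

\section{Graphs of large girth}

Let $H$ be a symmetric matrix on the vertices of $\Gamma$ with non-negative entries and $\|H\|\le1$. Assume that $H(x,y)=0$ if $\dist(x,y)>R$, where $R\ge1$, and that the girth exceeds $2R+1$. For a signing $s$, define $H_s(x,y)$ by multiplying $H(x,y)$ by the signs along the shortest path from $x$ to $y$. Let $\widetilde H$ be the lift of $H$ to the universal cover, with the same range $R$. If $\Gamma$ is disconnected, the cover is taken componentwise.

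\begin{theorem}\label{signing}
Let $0<\varepsilon\le1$ and $\|\widetilde H\|\le\mu\le1$. If the girth of $\Gamma$ is at least $C(R/\varepsilon)^{20}$, where $C=C(\Delta)$, then there is a signing for which all eigenvalues of $H_s$ are smaller than $\mu+\varepsilon$.
\end{theorem}

For the proof we need a lemma on non-backtracking matrices. For directed edges we write $e\to e'$ if $e=(u,v)$ and $e'=(v,w)$ with $w\ne u$. Consider real block matrices $W$ indexed by directed edges, with blocks of size at most $r\times r$, such that $W(e,e')=0$ unless $e\to e'$. Let $S$ be the block diagonal matrix which multiplies by $s(e)$.

\begin{lemma}\label{nb}
Let $\ell=2^t-1$ be sufficiently large in terms of $\Delta$, let the girth exceed $2\ell+2$, and let $1\le r,b\le\exp(\ell^{1/20})$. Suppose that at most $e^{\ell^2}$ such matrices $W$ are given. Assume that each has $\|W\|\le b$, and that all rows and columns of $W^n$, $0\le n\le\ell$, have Euclidean norm at most $b$. Then there is a signing with $\|(SW)^\ell\|\le\exp(\ell^{2/3})$ for all of them.
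\end{lemma}

\begin{proof}
Colour the edges by elements of a field with $q=2^a=e^{O(\ell)}$ elements, $q>\ell$, so that distinct edges within distance $\ell$ have distinct colours. Fix a subset $A$ of the field of density $p=1/(\ell+1)$. For a polynomial of degree less than $\ell$, let $I$ be the set of edges whose colour it maps into $A$. This gives a collection $\mathcal I$ of $e^{O(\ell^2)}$ sets. If the polynomial is uniformly random, any $\ell$ edges of distinct colours belong to $I$ independently, each with probability $p$.

For $J\subset E$ put $W_J=1_JSW$. By the girth assumption, each block of $W_J^n$, $n\le\ell$, comes from at most one path. It is either zero or, up to sign, the corresponding block of $W^n$. If $2m+1\le\ell$, it follows that
\begin{equation}\label{decouple}
p(1-p)^{2m}\,W_J^{2m+1}=\mathbb E_I\,Y,\qquad Y=W_{J\setminus I}^m\,W_{J\cap I}\,W_{J\setminus I}^m .
\end{equation}
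Indeed, a path contributes to $Y$ exactly when the middle one of its $2m+1$ signed edges is the only one in $I$.

Let $\mathcal J_j$ consist of the complements of unions of at most $j$ members of $\mathcal I$. Put $\kappa=\ell^5b^2r$, $L_0=1$ and $L_{k+1}=\kappa L_k^{3/2}$. We shall find a signing such that
\begin{equation}\label{ind}
\|W_J^{2^k-1}\|\le L_k\qquad(J\in\mathcal J_{t-k},\ 0\le k\le t).
\end{equation}

Let $k<t$, $m=2^k-1$, $J\in\mathcal J_{t-k-1}$ and $I\in\mathcal I$. Let $i$ run over the scalar indices belonging to the edges of $J\cap I$; there are at most $2r$ per edge. Let $u_i$ be the $i$-th column of $W_{J\setminus I}^m$ and $v_i$ the $i$-th row of $WW_{J\setminus I}^m$. Then
\[
Y=\sum_is(e(i))\,u_iv_i^{T},\qquad\|u_i\|,\|v_i\|\le b .
\]
These vectors do not depend on the signs in $I$. They are supported, and depend on signs, within distance $m+1$ of $e(i)$. Hence the vectors $c_i=(u_i,v_i)/2b$ form a local family, for which we take $\delta=\frac14L_k^{-1/2}$.

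As $W$, $k$, $J$ and $I$ vary, we obtain $\exp O(\ell^2\log\ell)$ families. Take the signing given by Theorem \ref{disc}, with $2r$ in place of $r$. Here $\Lambda\le\ell^3$.

Inequality (\ref{ind}) is trivial for $k=0$. Assume it for $k$. For unit vectors $x,y$ put $z_\pm=(x,\pm y)$. Since $J\setminus I\in\mathcal J_{t-k}$, we have $\sum_i\ip{z_\pm}{c_i}^2\le L_k^2$. Therefore
\[
|\ip{x}{Yy}|=b^2\Big|\sum_is(e(i))\big(\ip{z_+}{c_i}^2-\ip{z_-}{c_i}^2\big)\Big|
\le2b^2\,(28+1024r\Lambda)\,L_k^{3/2}.
\]
As $p(1-p)^{2m}\ge p/e$, identity (\ref{decouple}) yields (\ref{ind}) for $k+1$ when $\ell$ is large. Finally,
\[
\log L_t\le2(\ell+1)^{\log_2(3/2)}\log\kappa\le\ell^{2/3},
\]
because $\log_2(3/2)+\frac1{20}<\frac23$.
\end{proof}

The reduction to Lemma \ref{nb} is a formula of Ihara--Bass type with matrix weights; compare \cite{BC}.

\begin{proof}[Proof of Theorem \ref{signing}]
Since $\|H_s\|\le1$, it suffices to exclude eigenvalues $\lambda\in[\mu+\varepsilon,1]$. On the covering tree put $L=\lambda-\widetilde H$ and $G=L^{-1}$, so that $\varepsilon\le L\le2$. Let $B_v$ be the ball of radius $R$ about $v$. It has at most $r=\Delta^{R+1}$ vertices. For $e=(u,v)$ define
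\[
Z(e)=G(B_u,B_v)\,G(B_v,B_v)^{-1}.
\]
The inverse has norm at most $2$. The matrix $Z(e)$ is invariant under deck transformations, so $W_\lambda(e,e')=Z(e)$ for $e\to e'$ defines a block matrix on $\Gamma$.

Let $O$ be the branch of the tree at $v$ which contains $u$, with $B_v$ removed. We claim that
\begin{equation}\label{markov}
h|_O\in\ell^2(O)\ \text{ and }\ Lh=0\text{ on }O\quad\Longrightarrow\quad h|_{B_u}=Z(e)\,h|_{B_v}.
\end{equation}
Indeed, $k=G(\cdot,B_v)G(B_v,B_v)^{-1}h|_{B_v}$ is square summable, equals $h$ on $B_v$, and has $Lk=0$ on $O$. The operator $L$ couples $O$ only to $O\cup B_v$. So $d=1_O(h-k)$ satisfies $\ip{Ld}{d}=0$, and $d=0$. Since $B_u\subset O\cup B_v$, the claim follows.

Apply (\ref{markov}) repeatedly to columns of $G$. For a path $e_0\to\dots\to e_n$, where $e_j$ starts at $u_j$, this gives
\[
Z(e_0)\cdots Z(e_{n-1})=G(B_{u_0},B_{u_n})\,G(B_{u_n},B_{u_n})^{-1}.
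\]
Put $\gamma=\varepsilon/2R$. The series $G=\frac12\sum_j(1-L/2)^j$ shows that the part of $G\delta_x$ at distance at least $n$ from $x$ has norm at most $\varepsilon^{-1}e^{-\gamma n}$. A vertex lies in $B_u$ for at most $\Delta r$ directed edges $(u,v)$. Hence the rows and columns of $W_\lambda^n$ have norm at most $be^{-\gamma n}$, where $b=6\Delta r/\varepsilon$, as long as $2n+2$ is less than the girth. Also $\|e^\gamma W_\lambda\|\le b$ and $\|\partial_\lambda W_\lambda\|\le6\Delta\varepsilon^{-3}\le b^3$.

Choose $\ell=2^t-1$ comparable to $(C_1R/\varepsilon)^{20}$, with $C_1$ large. Then $b\le\exp(\ell^{1/20})$ and $\gamma\ell\ge\ell^{2/3}+1$. Apply Lemma \ref{nb} to the matrices $e^\gamma W_\lambda$, with $\lambda$ in a net of spacing $(2\ell b^{\ell+2})^{-1}$. This net has fewer than $e^{\ell^2}$ points. We get $\|(SW_\lambda)^\ell\|\le e^{-1}$ on the net, and thus
\begin{equation}\label{contr}
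\|(SW_\lambda)^\ell\|\le e^{-1}+\tfrac12<1\qquad\text{for all }\lambda\in[\mu+\varepsilon,1].
\end{equation}

Suppose that $H_sf=\lambda f$ with $f\ne0$. On the tree let $\omega(x)$ be the product of the signs along the path from a root to $x$. Let $\tilde f$ be $\omega$ times the lift of $f$, so that $L\tilde f=0$. For $e=(u,v)$, let $f_e$ equal $\tilde f$ at the vertices closer to $v$ than to $u$, and zero elsewhere. Then $Lf_e$ has finite support, and we may set $h_e=G(Lf_e)-f_e$.

We have $Lh_e=0$, and $h_e$ is square summable on the side of $u$. Because $GL\delta_v=\delta_v$,
\[
h_e=\sum_{e\to e'}h_{e'},\qquad\sum_{e'\text{ starts at }v}h_{e'}=-\tilde f .
\]
The vectors $\eta_e=\omega(u)h_e|_{B_u}$ are invariant under deck transformations, so they define a vector $\eta$ on $\Gamma$. The second identity shows that $\eta\ne0$. The first one and (\ref{markov}) show that $\eta=SW_\lambda\eta$. This contradicts (\ref{contr}).
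\end{proof}

\section{A sparse connected set}

Let $K_\rho$ be the operator which integrates a section over the ball of radius $\rho$, using parallel transport along geodesics. By Selberg's mean value property \cite[Ch.~1]{I}, it multiplies an eigenfunction with eigenvalue $\frac14-\tau^2$ by
\[
h_\rho(\tau)=2\sqrt2\int_{-\rho}^{\rho}\cosh(\tau t)\sqrt{\cosh\rho-\cosh t}\,dt .
\]
On $L^2(\HH)$ its norm is at most $h_\rho(0)$, by Schur's test with the function $y^{1/2}$. For $\rho\ge2$ and $0\le\tau\le\frac12$, the formula gives
\begin{equation}\label{selberg}
h_\rho(0)\le C\rho e^{\rho/2},\qquad h_\rho(\tau)\ge ce^{\rho/2+\tau\rho},\qquad h_1(\tau)-h_1(0)\ge c\tau^2 .
\end{equation}

\begin{theorem}\label{sparse}
Let $\rho$ be sufficiently large and $\sys X\ge e^{12\rho}$. There is a compact connected set $T\subset X$, within distance $3\rho$ of every point, with the following property. Let $T^+$ be its closed $4$-neighbourhood. For every character $\chi$ and every $\chi$-twisted eigenfunction $u$ with eigenvalue $\frac14-\tau^2$, $0<\tau\le\frac12$,
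\begin{equation}\label{deloc}
\|1_{T^+}u\|\le C\rho^{3/2}e^{-\tau\rho}\|u\| .
\end{equation}
\end{theorem}

We need a lemma on spanning trees. It is of the type proved by Aharoni and Berger \cite{AB}, and the argument follows Haxell \cite{Ha}.

\begin{lemma}\label{tree}
Let a symmetric conflict relation be given on pairs of distinct edges of a finite multigraph, each edge being in conflict with at most $D$ others. If every edge cut has at least $4(D+1)$ edges, then there is a spanning tree without conflicts.
\end{lemma}

\begin{proof}
Consider conflict-free spanning forests $F$ with the largest number of edges, and suppose that they are disconnected. For edges $x_1,\dots,x_k$, let $Y_j$ be the set of edges of $F$ in conflict with $x_j$, and let $U_j=Y_1\cup\dots\cup Y_j$. Call the sequence a chain if $Y_1,\dots,Y_{k-1}$ are non-empty and, for each $j$,
\begin{itemize}
\item[(i)] $x_j$ joins different components of $F\setminus U_{j-1}$;
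\item[(ii)] $x_j$ is neither equal to nor in conflict with any edge of $U_{j-1}\cup\{x_1,\dots,x_{j-1}\}$.
\end{itemize}
The sets $Y_j$ are then disjoint. Choose $F$ and a chain for which $(|Y_1|,\dots,|Y_k|,\infty)$ is lexicographically least.

Suppose that $k=0$ or $Y_k\neq\emptyset$. The forest $F\setminus U_k$ has at least $|U_k|+2$ components, so at least $2(D+1)(|U_k|+2)$ edges join different components. Condition (ii) excludes at most $(D+1)(k+|U_k|)\le2(D+1)|U_k|$ of them. Hence the chain can be extended, which contradicts minimality.

Suppose that $Y_k=\emptyset$. By maximality $F+x_k$ contains a cycle, and by (i) this cycle meets $U_{k-1}$. Let $j$ be least such that it contains an edge $y\in Y_j$. Then $F+x_k-y$ is a conflict-free forest. Since the cycle avoids $U_{j-1}$, the sequence $x_1,\dots,x_j$ is a chain for this forest, with sets $Y_1,\dots,Y_{j-1},Y_j-y$. This again contradicts minimality.
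\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
Let $Z$ be a maximal $1$-separated subset of $X$. We first choose $P\subset Z$ with
\begin{equation}\label{cover}
1\le|P\cap B(z,13\rho)|\le C\rho\qquad(z\in Z),
\end{equation}
as in the covering argument of \cite{FK}. Select each point of $Z$ independently with probability $A\rho e^{-13\rho}$. The expected count in (\ref{cover}) lies between $cA\rho$ and $CA\rho$. By Chernoff's inequality, the count is zero or more than twice its mean with probability at most $2e^{-cA\rho/3}$. Each such event shares variables with at most $Ce^{26\rho}$ others. The local lemma applies if $A$ is a large constant.

Let $T_0$ be the union of the closed balls of radius $11\rho$ about the points of $P$. Every point of $X$ is within $2\rho+1$ of $T_0$, and within $\rho+4$ of at most $C\rho$ of these balls.

To connect $T_0$, form a multigraph whose vertices are its components. Assign to each $z\in Z$ the component containing a nearest point of $P$. Each pair $z,z'$ with $\dist(z,z')\le2$ and different assigned components gives an edge between these components. With this edge we associate the closed ball of radius $2\rho+2$ about one of the two points. It meets both components. Two edges are in conflict if the centres of their balls are within $8\rho$. Each edge has at most $Ce^{8\rho}$ conflicts.

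Consider a cut of the multigraph. It divides the Voronoi cells of $Z$ into two regions. All points of $Z\cap B(p,11\rho)$, $p\in P$, are assigned to the component of $p$. So each region contains a ball of radius $11\rho-1$.

The common boundary of the regions is an edge-disjoint union of simple closed curves. If its length is less than $\sys X$, each curve bounds a disc. By the isoperimetric inequality in $\HH$, the area of the disc is at most the length of the curve. The sum of these discs modulo two is one of the two regions. In either case, therefore, the boundary has length at least $ce^{11\rho}$. Each side of a Voronoi cell has length at most $2$, so the cut has at least $ce^{11\rho}$ edges.

For large $\rho$, Lemma \ref{tree} gives a spanning tree without conflicts. Let $T$ be the union of $T_0$ and the balls associated with this tree. It is connected. No point is within $\rho+4$ of two of the added balls.

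It remains to prove (\ref{deloc}). The argument is in the spirit of \cite{BrL}. Write $v=1_{T^+}u=\sum v_i$, where the $v_i$ have disjoint supports, each in the $4$-neighbourhood of one of the balls forming $T$. At any point at most $C\rho$ of the sections $K_\rho v_i$ are non-zero. Each of them is supported in an embedded disc, where the bundle is trivial. Hence
\[
\|K_\rho v\|^2\le C\rho\sum_i\|K_\rho v_i\|^2\le C\rho\,h_\rho(0)^2\|v\|^2 .
\]
Now $h_\rho(\tau)\|v\|^2=\ip{K_\rho u}{v}\le\|u\|\,\|K_\rho v\|$, and (\ref{selberg}) completes the proof.
\end{proof}

\section{Surfaces with large systole}

\begin{theorem}\label{main}
There are absolute constants $C$ and $\sigma_0$ such that every surface $X$ with $\sigma=\sys X\ge\sigma_0$ has a non-trivial character $\chi$ with values $\pm1$ and
\[
\lambda(X,\chi)\ge\frac14-C\Big(\frac{\log\log\sigma}{\log\sigma}\Big)^2 .
\]
\end{theorem}

\begin{proof}
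Let $\varepsilon$ be small, and put $\rho=3\varepsilon^{-1/2}\log(1/\varepsilon)$ and $\eta=\varepsilon^2$. It suffices to find $\chi$ with $\lambda(X,\chi)\ge\frac14-\varepsilon$ when $\sys X\ge e^{A\rho}$, where $A$ is a large absolute constant. Such a character is necessarily non-trivial. Let $T$ be given by Theorem \ref{sparse}.

\smallskip
{\em The graph.} Take the Voronoi tessellation of a maximal $\eta$-separated set. Its cells are convex polygons, each lying between concentric discs of radii $\eta/2$ and $\eta$. The number of sides of a cell and the number of sides at a corner are bounded by an absolute constant $\Delta$. Let $\mathcal K$ be the graph formed by the corners and sides.

The boundaries of the closed cells which meet $T$ form a connected subgraph $\mathcal K_0$. Join all other corners to $\mathcal K_0$ by a breadth-first forest $F$. Its paths have at most $C\rho/\eta$ sides, and so have length at most $C\rho$. The subgraph $\mathcal T=\mathcal K_0\cup F$ is connected and contains every corner.

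Let $\Gamma$ be the graph whose vertices are the cells, two cells being adjacent if they share a side not in $\mathcal T$. A cycle of $n$ edges in $\Gamma$ can be drawn as a simple closed curve of length at most $2\eta n$ which avoids $\mathcal T$. It crosses some side exactly once. If the curve were contractible, it would separate the endpoints of that side, although $\mathcal T$ connects them. Thus
\begin{equation}\label{girth}
\text{the girth of $\Gamma$ is at least }\sys X .
\end{equation}

Next, consider two cells which do not meet $T$ and share a side $e$. If $e\notin F$, they are adjacent in $\Gamma$. Otherwise let $U$ be the set of corners whose path to $\mathcal K_0$ uses $e$. This set lies in a ball of radius $C\rho$, so $|U|\le e^{C\rho}$. The sides with exactly one endpoint in $U$ form a subgraph of the dual graph with even degrees. Among them only $e$ belongs to $\mathcal T$. Since $e$ lies on a cycle of this subgraph, the two cells are within distance $\Delta|U|$ in $\Gamma$.

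Let $V$ be the set of cells at distance more than $2$ from $T$. If two cells of $V$ are within distance $1$ in $X$, they are joined by a chain of at most $C/\eta$ cells which do not meet $T$, consecutive ones sharing a side. Their distance in $\Gamma$ is therefore at most $R=e^{C\rho}$. We take $A$ so large that $\sys X>10R$.

\smallskip
{\em The matrix.} Let $K=K_1/h_1(\frac12)$ be the operator of averaging over unit balls, and let $\mu=h_1(0)/h_1(\frac12)$. Using the untwisted operator $K$, define
\[
H(v,w)=\frac{\ip{K1_v}{1_w}}{\sqrt{|v|\,|w|}}\qquad(v,w\in V),
\]
and let all other entries be zero. Then $H$ has non-negative entries, range at most $R$ in $\Gamma$, and norm at most $1$.

We claim that $\|\widetilde H\|\le\mu$. Let $\widehat H$ be the matrix defined by the same formula on all cells of the lifted tessellation of $\HH$. It is a compression of $K$ on $L^2(\HH)$, so $\|\widehat H\|\le\mu$. The inclusion of $\Gamma$ in $X$ lifts to a map $p$ from the covering tree of each component to the cells of $\HH$. As $\sys X>10R$, we have $\widetilde H(x,y)\le\widehat H(px,py)$. By (\ref{girth}), a vertex of the tree is within distance $R$ of at most one vertex of a given fibre of $p$. For a function $f$ on the tree put $\hat f(a)=\big(\sum_{px=a}f(x)^2\big)^{1/2}$. The Cauchy--Schwarz inequality gives
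\[
|\ip{\widetilde Hf}{f}|\le\ip{\widehat H\hat f}{\hat f}\le\mu\|f\|^2 ,
\]
as claimed.

By (\ref{selberg}) there is $c_0\in(0,1)$ such that $K$ multiplies every eigenfunction with eigenvalue below $\frac14-\varepsilon$ by at least $\mu+c_0\varepsilon$. For large $A$, (\ref{girth}) allows us to apply Theorem \ref{signing}. We obtain a signing of $\Gamma$ with
\begin{equation}\label{upper}
H_s<\mu+\tfrac12c_0\varepsilon .
\end{equation}

\smallskip
{\em The character.} The signs are so far defined on the sides outside $\mathcal T$. Give the sides of $\mathcal T$ the sign $+1$. The number of corners at which the product of the incident signs is $-1$ is even. Pair these corners, and for each pair reverse the signs along a path in $\mathcal T$ joining them. Now the product is $+1$ at every corner, and the signs on $\Gamma$ are unchanged.

The signs are then transition functions of a flat real line bundle, trivialized over each cell. Let $\chi$ be its holonomy. Loops shorter than $\sys X$ have trivial holonomy. Hence $H_s$ is the compression of the $\chi$-twisted operator $K$ to the sections which are constant on each cell and vanish outside the cells of $V$.

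Suppose that $u$ is a normalized twisted eigenfunction with eigenvalue $\frac14-\tau^2$, where $\tau>\sqrt\varepsilon$. Let $f$ be its orthogonal projection onto these sections. The cells outside $V$ lie in $T^+$. By (\ref{deloc}) and the Poincar\'e inequality on the convex cells,
\[
\|u-f\|\le C\rho^{3/2}e^{-\sqrt\varepsilon\rho}+C\eta\|\nabla u\|\le C\varepsilon^2 .
\]
Since $\|K\|\le1$, it follows that $\ip{H_sf}{f}\ge\mu+c_0\varepsilon-C\varepsilon^2$, while $\|f\|\le1$. For small $\varepsilon$ this contradicts (\ref{upper}).
\end{proof}

\begin{corollary}\label{cor}
As $\sys X\to\infty$, we have $\max_\chi\lambda(X,\chi)\to\frac14$, uniformly over all surfaces.
\end{corollary}

\begin{proof}
Every flat bundle is trivial over an embedded disc of radius $\frac12\sys X$. The lowest Dirichlet eigenvalue of this disc tends to $\frac14$, which gives the upper bound. The lower bound is Theorem \ref{main}.
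\end{proof}

\section{Arbitrary closed surfaces}

\begin{theorem}\label{all}
For every $\varepsilon>0$ there is $n(\varepsilon)$ such that every surface $X$ has a cover $X_1$ of degree at most $n(\varepsilon)$ and an infinite tower $X_1\leftarrow X_2\leftarrow\cdots$ of connected double covers, in which no step creates an eigenvalue below $\frac14-\varepsilon$. In particular, $\lambda(X,\pi)\ge\frac14-\varepsilon$ for some orthogonal representation $\pi$ of dimension at most $n(\varepsilon)$.
\end{theorem}

We need two lemmas. The first enlarges the systole by a cover of bounded degree. The second removes very short geodesics.

\begin{lemma}\label{double}
If $\sys X\ge\sigma$, then $X$ has a connected cover with systole at least $2\sigma$, whose degree is bounded in terms of $\sigma$ alone.
\end{lemma}

\begin{proof}
A closed geodesic shorter than $2\sigma$ is primitive and simple, since otherwise it would split into two non-contractible loops. Fix such a geodesic and a point $x\in\HH$ above it. Each such geodesic which meets it gives a deck transformation moving $x$ by less than $4\sigma$. The orbit of $x$ is $\sigma$-separated, so there are at most $D(\sigma)$ of them. Hence the geodesics shorter than $2\sigma$ split into at most $D(\sigma)+1$ families of disjoint curves.

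Extend one family to a pants decomposition. Each pair of pants has a cyclic triple cover, obtained by sending its three oriented boundary curves to $1\in\mathbb Z/3\mathbb Z$. The preimage of each boundary curve is connected. These covers can therefore be glued to a triple cover of $X$, in which no curve of the family lifts to a closed curve. Do this for each family and take a component of the fibre product. It has degree at most $3^{D(\sigma)+1}$ and no closed geodesic shorter than $2\sigma$.
\end{proof}

\begin{lemma}\label{unpinch}
Let $0<a\le\frac12$. For every surface $X$ there are a surface $X'$ with $\sys X'\ge a$ and an identification of their fundamental groups such that, for every finite-dimensional orthogonal representation $\pi$,
\[
\lambda(X,\pi)\ge\min\Big\{\lambda(X',\pi),\frac14\Big\}-\frac3{\log^2a}.
\]
\end{lemma}

\begin{proof}
We use the collar theorem \cite[Theorems 4.1.1 and 4.1.6]{B}. The simple closed geodesics of length $l\le2\arsinh1$ have disjoint collars with metric
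\[
dr^2+f(r)^2d\theta^2,\qquad f(r)=l\cosh r,\quad\theta\in\mathbb R/\mathbb Z .
\]
On the boundary of a collar $f\ge2$. Every non-contractible loop shorter than $1$ lies in a collar.

From each collar with $l<a$ remove the annulus $\{f<a\}$, and glue its two boundary circles at equal values of $\theta$. We obtain a Riemann surface homeomorphic to $X$, with a continuous conformal metric $g_0$ inherited from $X$. Let $X'$ be this Riemann surface with its hyperbolic metric $g'$.

Near a seam, $g_0$ is the maximum of two smooth conformal metrics of curvature $-1$, obtained by continuing the metrics of the two sides. Elsewhere it has curvature $-1$. Ahlfors' argument \cite{A} now gives
\begin{equation}\label{ahlfors}
g_0\le g' .
\end{equation}
Indeed, at a maximum point of $g_0/g'$ there is a local metric $g_1\le g_0$ of curvature $-1$ which touches $g_0$. The Laplacian of $\log(g_1/g')$ is non-positive there, and by the curvature equation this means $g_1\le g'$ at that point.

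Consider a non-contractible loop of $g_0$-length less than $a$. If it meets a seam, it stays in the glued collar, which extends at least $\log(2/a)$ on either side because $|f'/f|\le1$. If it meets no seam, it lies in a collar by the collar theorem. In both cases it winds around an annulus on which $f\ge a$, which is impossible. By (\ref{ahlfors}), $\sys X'\ge a$.

On the collars with $l<a$ let $\vartheta$ be the function $\frac\pi2\log(f/a)/\log(1/a)$, truncated to $[0,\frac\pi2]$. Elsewhere let $\vartheta=\frac\pi2$. Then $|\nabla\vartheta|^2\le3/\log^2a$, and every section $u$ on $X$ satisfies
\[
\|\nabla u\|^2=\|\nabla(u\sin\vartheta)\|^2+\|\nabla(u\cos\vartheta)\|^2-\|u\nabla\vartheta\|^2 .
\]
The section $u\sin\vartheta$ vanishes on the removed annuli, so it may be regarded as a section on $X'$. By conformal invariance of the energy and (\ref{ahlfors}), the first term is at least $\lambda(X',\pi)\|u\sin\vartheta\|^2$.

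The section $u\cos\vartheta$ has compact support in the collars. Along each line $\theta=\mathrm{const}$, the substitution $w=v\sqrt{\cosh r}$ gives
\[
\int|v'|^2\cosh r\,dr=\int\Big(|w'|^2+\Big(\frac14+\frac1{4\cosh^2r}\Big)|w|^2\Big)dr\ge\frac14\int|v|^2\cosh r\,dr .
\]
So the second term is at least $\frac14\|u\cos\vartheta\|^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
We may assume $\varepsilon<\frac14$. Choose $a\le\frac12$ with $3/\log^2a\le\varepsilon/2$, and let $X'$ be given by Lemma \ref{unpinch}. Apply Lemma \ref{double} with $\sigma=a,2a,4a,\dots$, a number of times depending only on $\varepsilon$. This gives a cover $X_1'$ of degree at most $n(\varepsilon)$, whose systole is so large that the error in Theorem \ref{main} is at most $\varepsilon/2$.

The systole does not decrease under covers. So Theorem \ref{main} produces a tower $X_1'\leftarrow X_2'\leftarrow\cdots$ of connected double covers, with characters $\chi_k$ satisfying $\lambda(X_k',\chi_k)\ge\frac14-\frac\varepsilon2$.

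Let $X_k$ be the corresponding covers of $X$, and let $\pi_k$ be the representation of the fundamental group of $X$ induced from $\chi_k$. Induction preserves the twisted spectrum, both over $X$ and over $X'$. Hence Lemma \ref{unpinch} gives
\[
\lambda(X_k,\chi_k)=\lambda(X,\pi_k)\ge\frac14-\varepsilon .
\]
The dimension of $\pi_1$ equals the degree of $X_1\to X$, which proves the last assertion.
\end{proof}

\end{document}
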